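\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\So}{\mathscr{S}}
\newcommand{\Co}{\mathscr{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Existence and limiting shape of large amplitude solitary water waves with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For a Bond number $T>1/3$ and a Froude number $F>0$, we consider two-dimensional irrotational solitary waves on water of unit depth, whose free surface obeys
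\[
\frac{F^2}{2}\bigl(|\nabla\psi|^2-1\bigr)+y-1=T\kappa .
\]
Such waves are known to exist with small amplitude, for $F$ slightly below $1$. When $T\ge1/2$, we prove that there is a solitary wave of depression for every $F\in(0,1)$, and that the trough can lie at any height between the bed and the undisturbed level. As $F\to0^+$, the distance from the trough to the bed is of order $F^2$, and the surface converges to two static menisci meeting on the bed. When $4/\pi^2\le T<1/2$, the branch contains overhanging solitary waves and reaches a wave which touches itself and traps a bubble. When $1/3<T<4/\pi^2$, we determine exactly the Froude numbers for which there is a symmetric wave with unimodal surface speed. The proofs rest on an invariant cone. We write the problem in terms of the logarithm of the surface speed, and show that a suitable auxiliary operator preserves the even functions that decrease away from the origin.

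\medskip
{\small\noindent\textbf{Key Words:} Solitary water waves; surface tension; large amplitude; overhanging waves; invariant cone.}
\end{abstract}

\tableofcontents

\section{Introduction and main results}

A model with explicit solutions shows what to expect. Consider water of depth $d$, density $\varrho$ and surface tension $\sigma$ under gravity $g$, and a wave of speed $c$. The Froude number is $F=c/\sqrt{gd}$ and the Bond number is $T=\sigma/(\varrho gd^2)$. We take $d$ as the unit of length. In the long wave approximation of Korteweg and de Vries \cite{KdV}, the elevation $\eta$ of a steady wave satisfies
\[
\Bigl(T-\frac13\Bigr)\eta''=(1-F^2)\eta+\frac32\eta^2 .
\]
For \emph{strong surface tension}, that is $T>1/3$, and for every $F\in(0,1)$, this equation has the solution
\[
\eta(x)=-(1-F^2)\operatorname{sech}^2\Bigl(\frac x2\sqrt{\frac{1-F^2}{T-1/3}}\Bigr).
\]
It is a wave of depression. It flattens as $F\to1^-$, and its trough reaches the bed as $F\to0^+$. The approximation is justified only in the first of these limits.

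\vskip0.1in

The \textbf{full water wave problem} asks for a domain $\Omega$, lying between the bed $\{y=0\}$ and a curve $\Gamma\subset\{y>0\}$, and for a stream function $\psi$ such that
\begin{equation}\label{eqww}
\begin{cases}
\Delta\psi=0 & \text{in }\Omega,\\
\psi=0 & \text{on }\{y=0\},\\
\psi=1,\quad \dfrac{F^2}{2}\bigl(|\nabla\psi|^2-1\bigr)+y-1=T\kappa & \text{on }\Gamma,\\
\nabla\psi\to(0,1) & \text{as }|x|\to\infty .
\end{cases}
\end{equation}
Here $\kappa$ is the signed curvature, equal to $\eta''(1+\eta'^2)^{-3/2}$ if $\Gamma$ is the graph of $1+\eta$. We work with smooth solutions in the following sense. Let $S=\{s+it:0<t<1\}$. Then $\overline\Omega$ is the one-to-one image of $\overline S$ under a map $z$, holomorphic in $S$, with $\psi(z(s+it))=t$. Moreover $z'=e^f$, where $f$ and all its derivatives are bounded and $f\to0$ as $|s|\to\infty$. A \emph{solitary wave} is such a solution other than the uniform stream $f=0$. Convergence of waves means uniform convergence of $f$ and of each of its derivatives.

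For $T>1/3$ and $F$ slightly below $1$, solitary waves were constructed by Kirchg\"assner \cite{Ki}, Amick and Kirchg\"assner \cite{AK} and Sachs \cite{Sa}, and by minimization by Buffoni \cite{Bu}. Further families were found for $T<1/3$ in \cite{IK} and near $(T,F)=(1/3,1)$ in \cite{BGT}. All these waves have small amplitude. For $T=0$, by contrast, there has been a global theory since the work of Amick and Toland \cite{AT}; see also \cite{BBB}. That theory uses the maximum principle to keep the profile monotone along the branch, and monotonicity compensates for the unboundedness of the domain. The curvature term enters this argument with the wrong sign. We refer to \cite{Survey} for an account of the field. Depression waves of finite amplitude were computed by Hunter and Vanden-Broeck \cite{HV} in 1983 (see also \cite{VB}), but we know of no proof of their existence. This leads to three questions.

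\begin{itemize}
\item[\bf(Q1):] For strong surface tension, does the branch of small solitary waves continue to every Froude number in $(0,1)$?
\item[\bf(Q2):] Does the trough reach the bed as $F\to0^+$, and what is the limiting shape?
\item[\bf(Q3):] Can an irrotational solitary wave overhang, or trap a bubble?
\end{itemize}

We call a solitary wave \emph{unimodal} if it is symmetric about $\{x=0\}$ and the speed $|\nabla\psi|$ is nonincreasing along the right half of $\Gamma$. For $1/3<T<4/\pi^2$ we define $F_T>0$ by
\begin{equation}\label{eqFT}
F_T^2:=\min_{0<\mu<\pi/2}\,(1-T\mu^2)\frac{\tan\mu}{\mu}.
\end{equation}
We shall see that $8/\pi^2\le F_T^2<1$. Our first theorem concerns (Q1).

\begin{theorem}\label{thmexist}
Let $T>1/3$.
\begin{itemize}
\item[(i)] When $T\ge1/2$, problem \eqref{eqww} has a unimodal solitary wave if and only if $0<F<1$.
\item[(ii)] When $4/\pi^2\le T<1/2$, it has a unimodal solitary wave whenever $1-\sqrt{2T}<F^2<1$.
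\item[(iii)] When $1/3<T<4/\pi^2$, it has a unimodal solitary wave if and only if $F_T\le F<1$.
\end{itemize}
In each of these ranges, $\Gamma$ is the graph of $1+\eta$, where $\eta$ is even, negative and exponentially decaying, and $\eta'>0$ on $(0,\infty)$. The wave can be chosen so that it is joined to the uniform stream by a compact connected set of such waves.
\end{theorem}

Theorem \ref{thmexist} goes beyond \cite{AK,Bu,Ki,Sa} in three respects.
\begin{itemize}
\item There is no smallness condition. For $T\ge1/2$ the whole subcritical range of speeds is covered.
\item The profile and the surface speed stay monotone along the entire branch.
\item For unimodal waves the ranges in (i) and (iii) are exact. By Theorem \ref{thmover} below, the value $1/2$ in (i) cannot be lowered.
\end{itemize}

We turn to (Q2). For $0\le y<1$ define $\theta_0(y)\in(0,\pi)$ and $X_0(y)$ by
\begin{equation}\label{eqmeniscus}
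T\bigl(1-\cos\theta_0(y)\bigr)=\frac{(1-y)^2}{2},\qquad X_0(y)=\int_0^y\cot\theta_0(r)\,dr .
\end{equation}
The curve $x=X_0(y)$ is the static meniscus $T\kappa=y-1$ issuing from the origin.

\begin{theorem}\label{thmlimit}
Let $T\ge1/2$. There is $C=C(T)$ such that every unimodal solitary wave satisfies
\[
F^2\le 1+\eta(0)\le CF^2 .
\]
Every value of $1+\eta(0)$ in $(0,1)$ is attained. As $F\to0^+$, the surfaces $\Gamma$ converge in the Hausdorff distance to $\{(\pm X_0(y),y):0\le y<1\}$, which meets the bed at the angle $\arccos(1-\frac1{2T})$.
\end{theorem}

For $T<1/2$ this angle is obtuse and the two menisci cross. This is the origin of our answer to (Q3).

\begin{theorem}\label{thmover}
Let $4/\pi^2\le T<1/2$.
\begin{itemize}
\item[(i)] There are unimodal solitary waves which overhang: $\Gamma$ is a smooth embedded curve whose tangent has a negative horizontal component somewhere.
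\item[(ii)] A sequence of these waves converges to a limit with $F>0$ whose surface is a smooth curve that touches itself on $\{x=0\}$, without crossing, and encloses a bubble.
\item[(iii)] There is no unimodal solitary wave when $F$ is sufficiently small.
\end{itemize}
\end{theorem}

Overhanging \emph{periodic} capillary waves are given by the formulas of Crapper \cite{Cr} and Kinnersley \cite{Kin}, and Crapper's waves persist under weak gravity \cite{AAW,CEG}. Overhanging solitary gravity waves with constant \emph{vorticity} were constructed in \cite{DDMW}. The waves of Theorem \ref{thmover} are solitary and irrotational, and they are not obtained by perturbation.

\begin{remark}
The nonexistence statements concern unimodal waves only. For $T<4/\pi^2$ one expects waves with oscillating tails when $F$ passes below $F_T$, as in \cite{BGT}. We do not construct them, and we make no claim about uniqueness or about $T\le1/3$.
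\end{remark}

Our method comes from the work of Song and Zou \cite{SZ} on Schr\"odinger equations with prescribed mass. There the constrained gradient need not respect the positive cone. They replace it by an operator $G$, defined through a linear problem containing a fixed spectral shift, a normalization and an unknown multiplier, and arranged so that the multiplier has a good sign. An auxiliary problem of this kind also appears in \cite{TT}. We apply this device to the logarithm $u$ of the surface speed, in the cone of even nonnegative functions which decrease on $(0,\infty)$. The normalization is the value $u(0)$, and the multiplier corrects $F^2$.

The main new step is to find a form of \eqref{eqww} which respects the cone. We shall write it as
\[
\Bigl((1+TD^2)\frac{\tanh D}{D}-F^2\Bigr)u=\frac{\tanh D}{D}u-he^{-u}+F^2(\sinh u-u),
\]
where $h$, the depth of the surface below the undisturbed level, is a nonlinear and nonlocal function of $u$. The right-hand side preserves the cone, essentially because $\sin\theta\le\theta$. The inverse of the operator on the left preserves it if $T\ge4/\pi^2$. This threshold was found, for the kernel of the capillary--gravity Whitham equation, by Ehrnstr\"om, Johnson, Maehlen and Remonato \cite{EJMR}. For $T<4/\pi^2$ we show that a shift $F^2\ge F_T^2$ restores the property. Two further ingredients are borrowed. Cones of unimodal functions with the topology of locally uniform convergence were used for solitary waves in \cite{BBB}. Excluding a loss of compactness by means of the flow force is a standard technique, see for example \cite{CWW}.

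\vskip0.1in

Section \ref{secpre} sets up the conformal formulation. Section \ref{secest} contains the a priori estimates. In Section \ref{seccone} we construct the operator $G$ and prove the invariance of the cone. Theorem \ref{thmexist} is proved in Section \ref{secexist}, and Theorems \ref{thmlimit} and \ref{thmover} in Section \ref{secslow}.

\bigskip
\noindent\textbf{Notations}
\begin{itemize}
\item $T>1/3$ is fixed throughout. The letters $C,c$ denote positive constants which may change from line to line.
\item $\p$ is the cone of continuous, even, nonnegative functions on $\R$ which are nonincreasing on $[0,\infty)$. For $u\in\p$ we put $u_\infty=\lim_{s\to\infty}u(s)$. Unless stated otherwise, $\p$ carries the topology of locally uniform convergence.
\item For non-integer $r>0$, $C_b^r$ is the H\"older space of bounded functions on $\R$, and $C_b^\infty=\bigcap_rC_b^r$.
\item $\hat u(\xi)=\int u(s)e^{-is\xi}ds$, and $m(D)$ is the Fourier multiplier with symbol $m$.
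\item $\al_n=(n+\frac12)\pi$ for $n\ge0$, and $\ell(\xi)=(1+T\xi^2)\dfrac{\tanh\xi}{\xi}$.
\item $I_T=(0,1)$ if $T\ge4/\pi^2$, and $I_T=[F_T^2,1)$ if $T<4/\pi^2$.
\item A continuum is a nonempty compact connected metric space.
\end{itemize}

\section{Preliminary}\label{secpre}

We shall use a standard fact about multipliers, see \cite[Proposition 2.78]{BCD}. Let $e\in\{0,1\}$ and suppose that $m$ is a \emph{symbol of order $-e$}, that is, $|m^{(j)}(\xi)|\le C_j(1+|\xi|)^{-e-j}$ for all $j$. Then $m(D)$ is bounded from $C_b^r$ to $C_b^{r+e}$. If $e=1$, it is also bounded from $L^\infty$ to $C_b^{1/2}$.

Let $u$ be bounded and continuous. For $0\le t<1$ let $p_t$ be the positive kernel with $\hat p_t(\xi)=\cosh(t\xi)/\cosh\xi$, and put
\[
U(\cdot,t)=p_t*u,\qquad \Theta(s,t)=-\int_0^tU_s(s,t')\,dt',\qquad f=-U+i\Theta .
\]
Thus $U$ is the bounded harmonic function in $S$ with $U_t=0$ at $t=0$ and $U=u$ at $t=1$. The function $f$ is holomorphic in $S$ and real at $t=0$. We have
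\begin{equation}\label{eqK}
\int_0^1U(\cdot,t)\,dt=K*u,\qquad \hat K(\xi)=\frac{\tanh\xi}{\xi}=\sum_{n\ge0}\frac2{\xi^2+\al_n^2},\qquad K(s)=\sum_{n\ge0}\frac{e^{-\al_n|s|}}{\al_n}.
\end{equation}
We associate with $u$ two more functions of $s$:
\begin{equation}\label{eqhE}
h=1-\int_0^1e^{-U}\cos\Theta\,dt,\qquad E=\int_0^1(\cosh U\cos\Theta-1)\,dt .
\end{equation}
If $u\in C_b^r$, then $\Theta$ has the trace $\theta=-i\tanh(D)u\in C_b^r$ at $t=1$. In this case $\Theta(\cdot,t)=q_t*\theta$, where $q_t$ is the positive kernel with $\hat q_t(\xi)=\sinh(t\xi)/\sinh\xi$. Since $p_t$ and $q_t$ have mass at most $1$, a bound for $u$ in $C_b^r$ gives bounds in $C_b^r$ for $\theta$, $U(\cdot,t)$, $\Theta(\cdot,t)$ and $h$.

\begin{lemma}\label{lembasic}
\begin{itemize}
\item[(i)] Let $u_n\to u$ locally uniformly, with $\{u_n\}$ uniformly bounded. Then $h_n\to h$ and $E_n\to E$ pointwise. If $\{u_n\}$ is bounded in $C_b^{3/2}$, then also $\theta_n\to\theta$ in $C^1_{\rm loc}$.
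\item[(ii)] If $u\in C_b^{3/2}$, then
\begin{equation}\label{eqder}
(K*u)'=-\theta,\qquad h'=-e^{-u}\sin\theta,\qquad E'=-\sinh u\,\sin\theta .
\end{equation}
\item[(iii)] If $u\in\p$, then $h\to1-e^{-u_\infty}$ and $E\to\cosh u_\infty-1$ as $s\to\infty$. If in addition $u\in C_b^{3/2}$, then $\theta,\theta'\to0$.
\item[(iv)] If $u\in\p$ and $a=u(0)$, then $h\ge e^{-a}K*u$ on $\R$, and $h(0)<1$.
\end{itemize}
\end{lemma}

\begin{proof}
For a holomorphic function $w$ which is real at $t=0$, the Cauchy--Riemann equations give $\frac{d}{ds}\int_0^1\re w\,dt=\im w(s+i)$. Taking $w=f$, $e^f$ and $\cosh f$ yields (ii). In (i), $U_n$ and $\Theta_n$ converge pointwise in $S$ and the integrands in \eqref{eqhE} are bounded, so dominated convergence applies. The claim on $\theta_n=-(K*u_n)'$ follows from the Arzel\`a--Ascoli theorem. Part (iii) is (i) applied to the translates of $u$. For (iv), use $1-e^{-U}\cos\Theta\ge1-e^{-U}\ge e^{-a}U$, and note that $\Theta(0,\cdot)=0$ because $u$ is even.
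\end{proof}

We now reformulate \eqref{eqww} in the classical variables of Levi-Civita. For an even $u\in C_b^\infty$ let $z(\zeta)=\int_0^\zeta e^f$. This map sends the real axis increasingly onto itself, and
\begin{equation}\label{eqX}
z(s+i)=X(s)+i\bigl(1-h(s)\bigr),\qquad X(s)=\int_0^se^{-u}\cos\theta .
\end{equation}
The curve \eqref{eqX} has inclination $\theta$, length element $e^{-u}ds$ and curvature $\kappa=e^u\theta'$. If $z$ is one-to-one, then $\psi=\im z^{-1}$ satisfies $|\nabla\psi|=e^U$. The Bernoulli condition in \eqref{eqww} reads $T\kappa=\frac{F^2}2(e^{2u}-1)-h$, which is the same as
\begin{equation}\label{eqmain}
T\theta'+he^{-u}=F^2\sinh u .
\end{equation}

\begin{definition}
$\So$ is the set of all $u\in\p\cap C_b^\infty$ such that $u\ne0$, $u_\infty=0$, $h<1$, and \eqref{eqmain} holds for some $F=F(u)>0$. We also set $F(0)=1$.
\end{definition}

Unimodal solitary waves correspond exactly to those $u\in\So$ for which $z$ is one-to-one on $\overline S$.

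\vskip0.1in

Let $\M$ be the class of finite nonnegative measures $m$ on $\R$ with $m*\p\subset\p$.

\begin{lemma}\label{lemM}
The class $\M$ is closed under nonnegative linear combinations, convolution, and weak convergence against bounded continuous functions. It contains the Dirac mass at $0$ and every even, nonnegative, integrable function which is nonincreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Only the last assertion needs an argument. By the layer cake formula, it reduces to the fact that the convolution of the indicator functions of two symmetric intervals is even and nonincreasing on $(0,\infty)$.
\end{proof}

In particular $K\in\M$. By \eqref{eqder}, it follows that $\theta\ge0$ on $[0,\infty)$ for all $u\in\p\cap C_b^{3/2}$.

Finally we record three classical topological results. The first is the continuation principle of Leray--Schauder and Browder \cite{LS,Br}. The other two are in \cite[Chapters IV and V]{Na}.

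\begin{proposition}\label{proptop}
\begin{itemize}
\item[(i)] Let $B$ be a nonempty closed convex subset of a Banach space, and let $H:[a',a'']\times B\to B$ be continuous with relatively compact range. Then $\{(a,v):H(a,v)=v\}$ contains a continuum which meets both $\{a=a'\}$ and $\{a=a''\}$.
\item[(ii)] If $A$ is a proper closed subset of a continuum, then each component of $A$ meets the relative boundary of $A$.
\item[(iii)] A sequence of continua in a compact metric space has a subsequence which converges to a continuum in the Hausdorff distance.
\end{itemize}
\end{proposition}

\section{Froude numbers and amplitudes of unimodal waves}\label{secest}

To keep the surface above the bed in the approximating problems, we use the truncation
\[
\varphi(h)=\max\bigl\{0,\min\{h,4-3h\}\bigr\},\qquad \Phi(h)=\int_0^h\varphi .
\]
It satisfies $\varphi(h)=h$ on $[0,1]$, $-3\le\varphi'\le1$ and $\Phi\le2/3$. We first consider functions $u\in\p\cap C_b^{3/2}$ such that
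\begin{equation}\label{eqrho}
T\theta'+\varphi(h)e^{-u}=\rho\quad\text{for some }\rho\ge0 .
\end{equation}
For $\om\ge0$ we introduce the flow force
\[
Q_\om=\Phi(h)-T(1-\cos\theta)-\om E .
\]
By \eqref{eqder} and \eqref{eqrho},
\begin{equation}\label{eqQ}
Q_\om'=(\om\sinh u-\rho)\sin\theta .
\end{equation}

\begin{lemma}\label{lemangle}
Let $u\in\p\cap C_b^{3/2}$ satisfy \eqref{eqrho}, $u\ne0$ and $u_\infty=0$. Then, on $(0,\infty)$,
\[
0<\theta<\frac{2\pi}3,\qquad h'<0,\qquad 0<h<1,\qquad T(1-\cos\theta)\le\frac{h^2}2 .
\]
\end{lemma}

\begin{proof}
Since $K$ is strictly decreasing in $|s|$, for $s>0$ we have
\[
\theta(s)=\int_0^\infty\bigl(K(s-r)-K(s+r)\bigr)|u'(r)|\,dr>0 .
\]
Both $\theta$ and $Q_0$ vanish at infinity. Suppose that $\theta$ takes the value $\pi$, and let $s_1$ be the last point where it does. By \eqref{eqQ}, $Q_0'\le0$ on $[s_1,\infty)$. Hence $0\le Q_0(s_1)\le\frac23-2T$, which contradicts $T>1/3$.

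So $0<\theta<\pi$ on $(0,\infty)$, and $h$ decreases strictly from $h(0)<1$ to $0$. In particular $\Phi(h)=h^2/2$. Now $Q_0\ge0$ on $(0,\infty)$, which is the last inequality of the lemma. It gives $1-\cos\theta<3/2$, that is, $\theta<2\pi/3$.
\end{proof}

The next lemma says that no other uniform stream has both the Bernoulli constant and the flow force of the undisturbed one.

\begin{lemma}\label{lemconj}
Let $\om>0$. The equation $(1-e^{-b})e^{-b}=\om\sinh b$ has at most one root $b>0$, and exactly one if $\om<1$. At such a root,
\[
\tfrac12(1-e^{-b})^2-\om(\cosh b-1)>0 .
\]
\end{lemma}

\begin{proof}
With $r=e^{-b}\in(0,1)$ the equation becomes $\om=2r^2/(1+r)$. The displayed quantity then equals $(1-r)^3/(2+2r)$.
\end{proof}

For the rest of this section, $u\in\So$, $a=u(0)$ and $F=F(u)$. Lemma \ref{lemangle} applies with $\rho=F^2\sinh u$.

\begin{lemma}\label{lemF}
We have
\begin{equation}\label{eqff}
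T(1-\cos\theta)=\frac{h^2}2-F^2E\quad\text{on }\R,
\end{equation}
and
\begin{equation}\label{eqFbounds}
e^{-3a}\le F^2\le1-h(0)<1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqQ}, $Q_{F^2}$ is constant, and it vanishes at infinity. This is \eqref{eqff}. At $s=0$ it gives $h(0)^2=2F^2E(0)$. Since $(1-e^{-U})^2=2e^{-U}(\cosh U-1)$, the Cauchy--Schwarz inequality on the segment $s=0$ yields
\[
h(0)^2=\Bigl(\int_0^1(1-e^{-U})\,dt\Bigr)^2\le2\bigl(1-h(0)\bigr)E(0).
\]
Hence $F^2\le1-h(0)$.

Next integrate \eqref{eqmain} over $(-L,L)$. We use $\theta(L)=-\theta(-L)\ge0$, the inequality $\sinh u\le e^au$, and Lemma \ref{lembasic}(iv). This gives
\[
F^2e^a\int_{-L}^Lu\ \ge\ e^{-2a}\int_{-L}^LK*u .
\]
As $L\to\infty$ we have $\int_{-L}^L(K*u-u)\to0$, because $u_\infty=0$ and $K$ has mass $1$ and a finite first moment. The lower bound for $F^2$ follows.
\end{proof}

The main estimate is obtained by blow-up. The limit problem is the Liouville equation for the half-Laplacian, whose solutions are known (see for example \cite{DMR}). We include a short argument for the case needed here.

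\begin{proposition}\label{propbound}
There is $C_0=C_0(T)$ such that every $u\in\So$ satisfies
\[
F^2\sinh a\le C_0\qquad\text{and}\qquad |U(s,t)-u(s)|\le C_0\quad\text{in }S .
\]
\end{proposition}

\begin{proof}
Suppose that $M_n:=T^{-1}F_n^2\sinh a_n\to\infty$ along a sequence $u_n\in\So$. Then $a_n\to\infty$. Put
\[
g_n(\zeta)=f_n(i+\zeta/M_n)+a_n,\qquad -M_n\le\im\zeta\le0 .
\]
We have $g_n(0)=0$ and $\re g_n'(0)=0$, and $|\im g_n|\le2\pi/3$ by Lemma \ref{lemangle}. On the real axis $0\le\re g_n\le a_n$, and \eqref{eqmain} becomes
\begin{equation}\label{eqblow}
\im g_n'=\frac{\sinh(a_n-\re g_n)}{\sinh a_n}-\frac{h_n(\cdot/M_n)\,e^{\re g_n-a_n}}{TM_n}.
\end{equation}
So the bounded harmonic functions $\im g_n$ have uniformly Lipschitz boundary values. Therefore $g_n$ has uniformly bounded $C^{1/2}$ seminorm on all unit half-discs centered on $\R$. By the formula for $h'$ in \eqref{eqder}, the right-hand side of \eqref{eqblow} is then bounded in $C_b^{1/2}$. The Schauder estimates, applied twice, bound $g_n'$ in $C^{3/2}(\{-M_n/2\le\im\zeta\le0\})$.

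A subsequence thus converges in $C^2_{\rm loc}$ to a function $g$ on the closed lower half-plane. This function is holomorphic in the interior, $g'$ and $g''$ are bounded, and
\[
|\im g|\le\frac{2\pi}3,\qquad g(0)=0,\qquad g'(0)=i,\qquad \im g'=e^{-\re g}\ \text{ on }\R .
\]
Differentiating the last relation shows that $g''+\frac12(g')^2$ is real on $\R$. By reflection and Liouville's theorem it is constant. Since $\im g$ is bounded, $g'$ and $g''$ tend to $0$ as $\im\zeta\to-\infty$, so the constant is $0$. Hence $(e^{g/2})''=0$ and $e^{g/2}=1+i\zeta/2$. Then $\im g(s)=2\arctan(s/2)\to\pi$ as $s\to\infty$, a contradiction.

This proves the first bound. By \eqref{eqmain} it gives $|\theta'|\le C$. Since $U_t=\Theta_s=q_t*\theta'$, the second bound follows.
\end{proof}

We close the section by deciding which elements of $\So$ are physical waves.

\begin{lemma}\label{lemembed}
The map $z$ is one-to-one on $\overline S$ if and only if $X>0$ on $(0,\infty)$. If $(1-F^2)^2<2T$, then $X'>0$ on $\R$, and $\Gamma$ is the graph of $1+\eta$ with $\eta$ even, $\eta<0$, and $\eta'>0$ on $(0,\infty)$.
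\end{lemma}

\begin{proof}
The function $X$ is odd with $X'(0)>0$, and $h$ is even and strictly decreasing on $[0,\infty)$. So the curve \eqref{eqX} is simple exactly when $X>0$ on $(0,\infty)$. Assume this is the case. Since $h<1$, the map $z$ is one-to-one on $\partial S$. Since $z'\to1$ uniformly as $|s|\to\infty$, it is also one-to-one on each end of the strip, and $\re z\to\pm\infty$ there. Hence, for large $L$, it is one-to-one on the boundary of $[-L,L]\times[0,1]$. By the argument principle it is one-to-one on the whole rectangle, and therefore on $\overline S$.

If $(1-F^2)^2<2T$, then Lemma \ref{lemangle} and \eqref{eqFbounds} give $1-\cos\theta\le(1-F^2)^2/(2T)<1$. Thus $0<\theta<\pi/2$ on $(0,\infty)$, and the remaining assertions follow.
\end{proof}

\section{An auxiliary operator and cone invariance}\label{seccone}

For $\om\in(0,1)$ and $u\in\p$ we set
\[
R_\om(u)=K*u-\varphi(h)e^{-u}+\om(\sinh u-u).
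\]
If $u\in C_b^{3/2}$, then $\ell(D)u=K*u+T\theta'$. Consequently
\begin{equation}\label{eqsplit}
(\ell(D)-\om)u-R_\om(u)=T\theta'+\varphi(h)e^{-u}-\om\sinh u .
\end{equation}
We study the two terms on the left in turn.

Since $\xi\coth\xi\le1+\xi^2/3$, we have $\ell\ge1$ on $\R$. Hence $1/(\ell-\om)$ is a symbol of order $-1$. It is also holomorphic and $O(1/(1+|\xi|))$ in a strip around $\R$. By the Paley--Wiener theorem it is the Fourier transform of an even function $J_\om$ such that
\begin{equation}\label{eqJdecay}
e^{\mu|s|}J_\om\in L^1(\R)\quad\text{for some }\mu>0 .
\end{equation}

When $T<4/\pi^2$, the function minimized in \eqref{eqFT} is $\ell(i\mu)$. It equals $1-(T-\frac13)\mu^2+O(\mu^4)$ near $0$, and it tends to $+\infty$ as $\mu\to\pi/2$. By \eqref{eqK},
\[
\ell(i\mu)\ge\Bigl(1-\frac{\mu^2}{\al_0^2}\Bigr)\frac{2}{\al_0^2-\mu^2}=\frac8{\pi^2}\qquad\text{for }0<\mu<\frac\pi2 .
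\]
So the minimum is attained, $8/\pi^2\le F_T^2<1$, and every $\om\in I_T$ equals $\ell(i\mu)$ for some $\mu\in(0,\pi/2)$.

\begin{proposition}\label{propkernel}
If $\om\in I_T$, then $J_\om\in\M$.
\end{proposition}

\begin{proof}
\emph{A class of symbols:} Let $b>0$, let $\{b_n\}$ be bounded and nonnegative, and put
\begin{equation}\label{eqB}
B(\xi)=b+\sum_{n\ge0}b_n\frac{\xi^2}{\xi^2+\al_n^2}.
\end{equation}
We claim that $1/B$ is the Fourier transform of an element of $\M$. Let $B_N$ be the same expression with the sum restricted to $n\le N$. Then $B_N=A_N-\hat j_N$, where
\[
A_N=b+\sum_{n\le N}b_n,\qquad j_N(s)=\sum_{n\le N}\frac{b_n\al_n}2e^{-\al_n|s|}.
\]
The function $j_N$ lies in $\M$ and has mass $A_N-b<A_N$. By Lemma \ref{lemM}, $1/B_N=\sum_{k\ge0}A_N^{-k-1}\hat j_N^{\,k}$ is the transform of a measure in $\M$. By L\'evy's continuity theorem these measures converge weakly as $N\to\infty$, and the claim follows.

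\vskip0.05in
\emph{The case $T\ge4/\pi^2$:} From \eqref{eqK} we obtain
\begin{equation}\label{eqell}
\ell(\xi)=1+\sum_{n\ge0}c_n\frac{\xi^2}{\xi^2+\al_n^2},\qquad c_n=2(T-\al_n^{-2}).
\end{equation}
All $c_n$ are nonnegative. So $\ell-\om$ has the form \eqref{eqB}, and we are done.

\vskip0.05in
\emph{The case $T<4/\pi^2$:} Now $c_0<0$, while $c_n>0$ for $n\ge1$. Choose $\mu\in(0,\al_0)$ with $\ell(i\mu)=\om$. Subtracting the value of \eqref{eqell} at $i\mu$ gives
\[
\ell(\xi)-\om=(\xi^2+\mu^2)\sum_{n\ge0}\frac{d_n}{\xi^2+\al_n^2},\qquad d_n=\frac{c_n\al_n^2}{\al_n^2-\mu^2}.
\]
Put $B(\xi)=\sum_nd_n(\xi^2+\al_0^2)/(\xi^2+\al_n^2)$. This function has the form \eqref{eqB}, with
\[
b_n=d_n\Bigl(1-\frac{\al_0^2}{\al_n^2}\Bigr)\ge0,\qquad b=B(0)=\frac{\al_0^2(1-\om)}{\mu^2}>0 .
\]
The negative coefficient has disappeared, since $b_0=0$. Finally
\[
\frac1{\ell(\xi)-\om}=\Bigl(1+\frac{\al_0^2-\mu^2}{\xi^2+\mu^2}\Bigr)\frac1{B(\xi)},
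\]
and both factors are transforms of elements of $\M$.
\end{proof}

\begin{proposition}\label{propR}
For every $\om\in(0,1)$, the map $R_\om$ sends $\p$ into $\p$. Moreover, with $a=u(0)$,
\begin{equation}\label{eqRsmall}
R_\om(u)\le a(1-e^{-2a})+\sinh a-a .
\end{equation}
\end{proposition}

\begin{proof}
The function $R_\om(u)$ is even and continuous. Suppose first that $u\in\p\cap C_b^\infty$. Then $R_\om(u)$ is Lipschitz. By \eqref{eqder}, for almost every $s>0$,
\[
R_\om(u)'=-\bigl(\theta-\gamma e^{-2u}\sin\theta\bigr)+\bigl(\varphi(h)e^{-u}+\om(\cosh u-1)\bigr)u' ,
\]
where $\gamma=\gamma(s)\in[-3,1]$ is a slope of $\varphi$. The second term is nonpositive. For the first, recall that $\theta\ge0$. If $\theta\le\pi$, then $\gamma e^{-2u}\sin\theta\le\sin\theta\le\theta$. If $\theta>\pi$, then $\gamma e^{-2u}\sin\theta\le3<\theta$. Hence $R_\om(u)$ is nonincreasing on $[0,\infty)$. The same holds for every $u\in\p$: convolve $u$ with Gaussians and use Lemmas \ref{lemM} and \ref{lembasic}(i).

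By Lemma \ref{lembasic}(iii), the limit of $R_\om(u)$ at infinity is at least $u_\infty-(1-e^{-u_\infty})\ge0$. So $R_\om(u)\in\p$. Its maximum is attained at $0$, where Lemma \ref{lembasic}(iv) gives \eqref{eqRsmall}.
\end{proof}

We now fix a shift $\bar\om\in I_T$ and write $J=J_{\bar\om}$, $R=R_{\bar\om}$. For $0<\ep\le1$ let
\[
\chi_\ep(s)=e^{-\ep s^2},\qquad W_\ep(u)=\chi_\ep\,(\sinh u+\ep).
\]
Clearly $W_\ep(\p)\subset\p$. Given $u\in\p\setminus\{0\}$, and following the pattern of \cite[Proposition 5.1]{SZ}, we look for a bounded function $w$ and a multiplier $\nu\in\R$ such that
\begin{equation}\label{eqaux}
(\ell(D)-\bar\om)w=R(u)+\nu W_\ep(u),\qquad w(0)=u(0).
\end{equation}
The unique solution is $w=J*(R(u)+\nu W_\ep(u))$ with
\[
\nu=\nu_\ep(u):=\frac{u(0)-(J*R(u))(0)}{(J*W_\ep(u))(0)} .
\]
With $\nu^+=\max\{\nu,0\}$, we define
\[
G_\ep(u)=\min\Bigl\{u(0),\ J*\bigl(R(u)+\nu_\ep(u)^+W_\ep(u)\bigr)\Bigr\}.
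\]

\begin{lemma}\label{lemG}
\begin{itemize}
\item[(i)] $G_\ep(u)\in\p$ and $G_\ep(u)(0)=u(0)$. If $\nu_\ep(u)\ge0$, then $G_\ep(u)$ is the solution $w$ of \eqref{eqaux}.
\item[(ii)] For every $a_1>0$, the maps $\nu_\ep$ and $G_\ep$ are continuous on $\{u\in\p:0<u(0)\le a_1\}$, and the image of this set under $G_\ep$ is relatively compact in $\p$.
\item[(iii)] There is $a_0>0$, independent of $\ep$, such that $\nu_\ep(u)>0$ whenever $0<u(0)<a_0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Propositions \ref{propkernel} and \ref{propR}, the convolution in the definition of $G_\ep$ belongs to $\p$. Its value at $0$ equals $u(0)$ if $\nu_\ep(u)\ge0$, and exceeds $u(0)$ otherwise. This gives (i).

Continuity in (ii) follows from Lemma \ref{lembasic}(i) and dominated convergence. The denominator of $\nu_\ep$ is at least $\ep(J*\chi_\ep)(0)>0$. Hence the functions which are convolved with $J\in L^1$ are uniformly bounded, and the image of $G_\ep$ is equicontinuous.

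Part (iii) holds because the right-hand side of \eqref{eqRsmall} is $O(a^2)$ as $a\to0$.
\end{proof}

\section{Solitary waves obtained by continuation}\label{secexist}

\subsection{Approximating problems with a localized multiplier}

We keep $\bar\om\in I_T$ fixed, and choose $a_1$ so that
\begin{equation}\label{eqa1}
\bar\om\sinh a_1>C_0 ,
\end{equation}
with $C_0$ from Proposition \ref{propbound}. Let
\[
Z_\ep=\bigl\{u\in\p:\ \ep\le u(0)\le a_1,\ G_\ep(u)=u,\ \nu_\ep(u)\ge0\bigr\}.
\]

\begin{lemma}\label{lemZ}
There is $C$, independent of $\ep$, such that $\nu:=\nu_\ep(u)\le C$ and $\|u\|_{C_b^{3/2}}\le C$ for all $u\in Z_\ep$. Moreover
\begin{equation}\label{eqapprox}
T\theta'+\varphi(h)e^{-u}=\bar\om\sinh u+\nu\chi_\ep(\sinh u+\ep).
\end{equation}
\end{lemma}

\begin{proof}
We have $u=J*(R(u)+\nu W_\ep(u))\ge\nu J*(\chi_\ep u)$. Fix $r>0$ with $c:=\int_0^rJ>0$. Integration over $(-r,r)$ gives
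\[
\int_{-r}^ru\ \ge\ \nu\,c\,e^{-r^2}\int_{-r}^ru .
\]
So $\nu$ is bounded, and $R(u)+\nu W_\ep(u)$ is bounded in $L^\infty$. Since $\hat J$ has order $-1$, $u$ is bounded in $C_b^{1/2}$. Then $R(u)+\nu W_\ep(u)$ is bounded in $C_b^{1/2}$, and $u$ is bounded in $C_b^{3/2}$. Equation \eqref{eqapprox} follows from \eqref{eqsplit}.
\end{proof}

\begin{lemma}\label{lemcont}
For all small $\ep>0$ there is a continuum $\Co_\ep\subset Z_\ep$ with the following properties.
\begin{itemize}
\item[(i)] It contains a function $u_\ep^0$ with $u_\ep^0(0)=\ep$.
\item[(ii)] It contains a function $u_\ep^1$ such that either $u_\ep^1(0)=a_1$, or $\nu_\ep(u_\ep^1)=0$ and $u_\ep^1(0)\ge a_0$.
\item[(iii)] Every $u\in\Co_\ep$ satisfies $Q_\om\le C\ep$ on $[0,\infty)$, where $\om=\bar\om+\nu_\ep(u)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar b$ be the root given by Lemma \ref{lemconj} for $\bar\om$, and let $\ep<\min\{1,a_0,a_1,\bar b\}$.

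Consider the Banach space of continuous functions for which the norm $\sup|v(s)|/(1+|s|)$ is finite. The set $B=\{v\in\p:v(0)=1\}$ is closed and convex in it, and on $B$ the norm induces locally uniform convergence. By Lemma \ref{lemG}, Proposition \ref{proptop}(i) applies to $H(a,v)=a^{-1}G_\ep(av)$ on $[\ep,a_1]\times B$. Setting $u=av$, we get a continuum $\Co'$ of fixed points of $G_\ep$, on which $u(0)$ takes all values in $[\ep,a_1]$.

Pick $u^0_\ep\in\Co'$ with $u_\ep^0(0)=\ep$. Then $\nu_\ep(u_\ep^0)>0$. Let $\Co_\ep$ be the component of $\Co'\cap\{\nu_\ep\ge0\}$ containing $u_\ep^0$. By Proposition \ref{proptop}(ii), either $\Co_\ep=\Co'$ or $\nu_\ep$ vanishes somewhere on $\Co_\ep$. Together with Lemma \ref{lemG}(iii), this proves (i) and (ii).

Next we show that $u_\infty=0$ on $\Co_\ep$. Letting $s\to\infty$ in \eqref{eqapprox}, we find $u_\infty\in\{0,\bar b\}$. By Lemma \ref{lemconj}, $Q_{\bar\om}(\infty)$ equals $0$ in the first case and a fixed positive number in the second. On the other hand, \eqref{eqQ} gives
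\[
Q_{\bar\om}(\infty)=Q_{\bar\om}(0)-\nu_\ep(u)\int_0^\infty\chi_\ep(\sinh u+\ep)\sin\theta\,ds .
\]
The right-hand side is continuous on $Z_\ep$, by Lemmas \ref{lembasic}(i) and \ref{lemZ} and because $\chi_\ep$ is integrable. It is therefore constant on $\Co_\ep$. It vanishes at $u_\ep^0$, since $\ep<\bar b$. Hence $u_\infty=0$ on $\Co_\ep$.

Lemma \ref{lemangle} now gives $\sin\theta\ge0$ on $[0,\infty)$. There, with $\nu=\nu_\ep(u)$,
\[
Q_\om'=\nu\bigl((1-\chi_\ep)\sinh u-\ep\chi_\ep\bigr)\sin\theta\ge-\nu\ep\theta .
\]
Since $Q_\om(\infty)=0$ and $\int_0^\infty\theta=(K*u)(0)\le a_1$, we obtain (iii).
\end{proof}

We can now let $\ep\to0$. Property (iii) prevents the limit from tending to a nonzero constant at infinity.

\begin{proposition}\label{propbranch}
For every $\bar\om\in I_T$ there is a set $\Co\subset\So\cup\{0\}$ which contains $0$ and is compact and connected in every $C_b^r$. The function $F$ is continuous on $\Co$, and $F^2$ maps $\Co$ onto $[\bar\om,1]$.
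\end{proposition}

\begin{proof}
By Lemma \ref{lemZ}, all the sets $\Co_\ep$ lie in one compact subset of $\p$. Along a sequence $\ep_n\to0$ they converge to a continuum $\Co$. It contains $0$ by Lemma \ref{lemcont}(i).

Let $u\in\Co\setminus\{0\}$. Choose $u_n\in\Co_{\ep_n}$ with $u_n\to u$. Along a subsequence, $\nu_{\ep_n}(u_n)\to\nu\ge0$. Put $\om=\bar\om+\nu$. Then $u\in C_b^{3/2}$, and Lemmas \ref{lembasic}(i), \ref{lemZ} and \ref{lemcont}(iii) give
\[
T\theta'+\varphi(h)e^{-u}=\om\sinh u,\qquad Q_\om\le0\ \text{ on }[0,\infty).
\]
Let $s\to\infty$. If $u_\infty>0$, Lemma \ref{lemconj} would give $Q_\om(\infty)>0$. So $u_\infty=0$, and Lemma \ref{lemangle} shows that $0<h<1$ and $\varphi(h)=h$. We may then iterate the identity $u=J*(R(u)+\nu\sinh u)$ to bound $u$ in every $C_b^r$, uniformly on $\Co$. Thus $u\in\So$ and $F(u)^2=\om\ge\bar\om$.

If a sequence in $\p$ converges locally uniformly to a function which vanishes at infinity, then it converges uniformly. By interpolation, the topology of $\Co$ is therefore that of each $C_b^r$. The formula $F^2=h(0)^2/(2E(0))$ shows that $F$ is continuous on $\Co\setminus\{0\}$. Continuity at $0$ follows from \eqref{eqFbounds}.

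Finally, a subsequence of $u^1_{\ep_n}$ converges to some $u^1\in\Co\setminus\{0\}$. Either $u^1(0)=a_1$ or $F(u^1)^2=\bar\om$. The first case is excluded by \eqref{eqa1} and Proposition \ref{propbound}. So $F^2$ takes the values $\bar\om$ and $1$ on $\Co$, and hence all values between them.
\end{proof}

\subsection{Decay at infinity and a necessary condition}

The first part of the next proof is a standard argument for convolution equations, compare \cite{BL}.

\begin{proposition}\label{propdecay}
Let $u\in\So$. Then $u$ and $h$ decay exponentially, and $F(u)^2\in I_T$.
\end{proposition}

\begin{proof}
Let $\om=F(u)^2$, which lies in $(0,1)$ by \eqref{eqFbounds}, and put $\mathcal R=R_\om(u)$. By \eqref{eqsplit}, $u=J_\om*\mathcal R$.

\vskip0.05in
\emph{Decay:} Integrating \eqref{eqder} from infinity gives $h\le K*u$. From \eqref{eqK} and \eqref{eqhE} we get $K*u-h\le\frac12\int_0^1U^2dt$. Now
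\[
\mathcal R=(K*u-h)+h(1-e^{-u})+\om(\sinh u-u).
\]
Using Jensen's inequality, we deduce that
\begin{equation}\label{eqRquad}
0\le\mathcal R\le C\Bigl(u^2+\int_0^1U^2dt\Bigr)\le C\bigl(u^2+K*(u^2)\bigr).
\end{equation}
By \eqref{eqJdecay}, $u\le V*(u^2)$ for a kernel $V\ge0$ with $e^{\mu|s|}V\in L^1$ for some $\mu>0$. The weights $e_n(s)=\min\{e^{\mu|s|},n\}$ satisfy $e_n(s)\le e^{\mu|s-r|}e_n(r)$. Since $u_\infty=0$, it follows that
\[
\|e_nu\|_\infty\le C\|e_nu^2\|_\infty\le\tfrac12\|e_nu\|_\infty+C',
\]
with $C'$ independent of $n$. Hence $u$ decays exponentially, and so does $h\le K*u$.

\vskip0.05in
\emph{Necessary condition:} Only the case $T<4/\pi^2$ needs a proof. Suppose that $\om<F_T^2$, so that $\ell(i\mu)>\om$ on $[0,\pi/2)$. Let
\[
\mu_*=\sup\Bigl\{\mu:\int_0^\infty ue^{\mu s}ds<\infty\Bigr\}>0,\qquad \mu_1=\min\{\mu_*,\pi/2\}.
\]
For $0<\mu<\mu_1$, monotonicity gives $u\le Ce^{-\mu|s|}$. Since $\int p_te^{\mu s}ds=\cos(\mu t)/\cos\mu$, the same bound holds for $U$. By the first upper bound in \eqref{eqRquad}, $\hat{\mathcal R}$ is holomorphic for $|\im\xi|<2\mu_1$. By analytic continuation, $(\ell-\om)\hat u=\hat{\mathcal R}$ for $|\im\xi|<\mu_1$. In particular
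\[
\int_\R u(s)\cosh(\mu s)\,ds=\frac{\hat{\mathcal R}(i\mu)}{\ell(i\mu)-\om},\qquad 0\le\mu<\mu_1 .
\]
If $\mu_1=\pi/2$, the right-hand side tends to $0$ as $\mu\to\pi/2$, while the left-hand side is at least $\int u>0$. This is impossible. If $\mu_1=\mu_*<\pi/2$, the identity extends $\mu\mapsto\int_0^\infty ue^{\mu s}ds$ holomorphically across $\mu_*$. This contradicts Landau's theorem, which states that the Laplace transform of a nonnegative function is singular at the real point of its axis of convergence \cite[Chapter II, Theorem 5b]{Wi}.
\end{proof}

\subsection{Proof of Theorem \ref{thmexist}}

\begin{proof}[Proof of Theorem \ref{thmexist}]
Let $F$ be in one of the three stated ranges. Then $F^2\in I_T$ and $(1-F^2)^2<2T$; in case (iii) the latter holds because $F^2\ge8/\pi^2$. Apply Proposition \ref{propbranch} with $\bar\om=F^2$. Every $u\in\Co\setminus\{0\}$ has $F\le F(u)<1$. By Lemma \ref{lemembed} and Proposition \ref{propdecay}, it is a unimodal solitary wave whose surface is a graph with the stated properties. One of these waves has Froude number $F$.

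Conversely, every unimodal solitary wave comes from an element of $\So$. The necessity in (i) and (iii) thus follows from Proposition \ref{propdecay}.
\end{proof}

\section{Slow waves and overhanging waves}\label{secslow}

\subsection{The limit of small Froude number}

Let $u\in\So$ and $y_0=1-h(0)$. By Lemma \ref{lemangle}, the right half of the curve \eqref{eqX} can be parametrized by the height $y=1-h\in[y_0,1)$. We write it as $x=x_u(y)$, so that $dx_u/dy=\cot\theta$. The next result does not assume that $z$ is one-to-one.

\begin{proposition}\label{propslow}
There is $C=C(T)$ such that $F^2\le y_0\le CF^2$ for all $u\in\So$. If $u_n\in\So$ and $F(u_n)\to0$, then $x_{u_n}\to X_0$ locally uniformly in $(0,1)$, and the curves \eqref{eqX} converge in the Hausdorff distance to $\{(\pm X_0(y),y):0\le y<1\}$.
\end{proposition}

\begin{proof}
By \eqref{eqder} and Lemma \ref{lemangle}, $E\ge0$. By \eqref{eqhE} and the second bound in Proposition \ref{propbound}, there is $C_1=C_1(T)$ such that
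\begin{equation}\label{e:neck}
y\le C_1e^{-u},\qquad 0\le E\le C_1e^u .
\end{equation}

\emph{Height of the trough:} The lower bound is \eqref{eqFbounds}. With $a=u(0)$, \eqref{eqff} gives $(1-y_0)^2=2F^2E(0)\le F^2e^a$. Hence $y_0(1-y_0)^2\le C_1F^2$, which proves the upper bound if $y_0\le1/2$. If $y_0>1/2$, then $e^a\le2C_1$. In that case $F^2\ge(2C_1)^{-3}$ by \eqref{eqFbounds}, and the bound is trivial.

\vskip0.05in
\emph{Away from the bed:} By \eqref{eqff} and \eqref{e:neck},
\begin{equation}\label{eqouter}
\Bigl|T(1-\cos\theta)-\frac{(1-y)^2}2\Bigr|\le C_1F^2e^u\le\frac{C_1^2F^2}{y}.
\end{equation}
So, as $F\to0$, the angle $\theta$ converges to $\theta_0$ locally uniformly in $y\in(0,1)$.

\vskip0.05in
\emph{Near the bed:} Let $F$ be small and $0<\delta\le1/2$. We claim that the part of the right half of the curve below height $\delta$ has length at most $C(F^2+\delta)$. Let $N$ be the set of $s\ge0$ where $C_1F^2e^{u}\ge1/16$. It is empty or an interval starting at $0$. On $N$,
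\[
T\kappa=\frac{F^2}2(e^{2u}-1)-h\ge cF^{-2}.
\]
Since $\kappa$ is the derivative of $\theta$ with respect to arc length and $0\le\theta<\pi$, the corresponding arc has length at most $CF^2$. Outside $N$ and below height $1/2$, \eqref{eqouter} gives $T(1-\cos\theta)\ge1/16$. Together with $\theta<2\pi/3$, this yields $\sin\theta\ge c$. The remaining arc therefore has length at most $\delta/c$, and the claim is proved.

\vskip0.05in
\emph{Conclusion:} We have $x_u(y)=x_u(\delta)+\int_\delta^y\cot\theta$ and $|x_u(\delta)|\le C(F^2+\delta)$. Letting first $F\to0$ and then $\delta\to0$, we find that $x_{u_n}\to X_0$ locally uniformly.

For the Hausdorff convergence, compare the right halves of the two curves. Below height $\delta$, both lie within $C(F^2+\delta)$ of the origin. Between heights $\delta$ and $1-\delta$, the convergence is uniform. Above height $1-\delta$, Lemma \ref{lemangle} and \eqref{eqmeniscus} give $\theta,\theta_0<\pi/2$. There both curves are graphs over half-lines with converging endpoints, and both lie in $\{1-\delta\le y<1\}$. Since $\delta$ is arbitrary, the proof is finished.
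\end{proof}

\subsection{Proofs of Theorems \ref{thmlimit} and \ref{thmover}}

\begin{proof}[Proof of Theorem \ref{thmlimit}]
The inequalities and the convergence are contained in Proposition \ref{propslow}. The angle is read off from \eqref{eqmeniscus}. For $T\ge1/2$, every element of $\So$ is a solitary wave by Lemma \ref{lemembed}. On the continuum of Proposition \ref{propbranch}, the continuous function $1-h(0)$ takes the value $1$ and a value at most $C\bar\om$. Since $\bar\om\in(0,1)$ is arbitrary, every height in $(0,1)$ is attained.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmover}]
Since $T<1/2$, we have $\theta_0(0)>\pi/2$. So $X_0(y)<0$ for small $y>0$. By Proposition \ref{propslow} there is $\bar\om\in(0,1)=I_T$ with the following property: for every $u\in\So$ with $F(u)^2\le\bar\om$, the function $X$ is negative somewhere in $(0,\infty)$. In view of Lemma \ref{lemembed}, this proves (iii).

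Let $\Co$ be the continuum of Proposition \ref{propbranch} for this $\bar\om$, and define
\[
m(u)=\inf_{s>0}\frac{X(s)}{s},\qquad u\in\Co .
\]
The quotient is an average of $X'=e^{-u}\cos\theta$, so $m$ is continuous on $\Co$. The quotient tends to $e^{-u(0)}$ as $s\to0$ and to $1$ as $s\to\infty$. Hence $m(u)>0$ exactly when $X>0$ on $(0,\infty)$, that is, exactly when $z$ is one-to-one.

The set $\{m>0\}$ is open in $\Co$ and contains $0$, but it is not all of $\Co$. Since $\Co$ is connected, there are $u_n,u_*\in\Co$ with
\[
m(u_n)>0,\qquad u_n\to u_*,\qquad m(u_*)=0 .
\]
For $u_*$ we have $X\ge0$ on $(0,\infty)$, and $X$ has a first positive zero $s_*$. The two halves of its surface therefore lie in $\{x\ge0\}$ and $\{x\le0\}$, and they touch at $(0,1-h(s_*))$. The arc $|s|\le s_*$ is a simple closed curve, which bounds the bubble. Also $F(u_*)^2\ge\bar\om>0$.

Finally, $X>0$ on $(0,s_*)$ and $X(s_*)=0$, so $X'$ is negative somewhere for $u_*$. The same is then true for $u_n$ when $n$ is large. These $u_n$ are overhanging unimodal solitary waves, which proves (i) and (ii).
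\end{proof}

\end{document}
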